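\documentclass[a4paper,11pt]{article}

\usepackage{amsthm,amsmath,amsfonts,amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newcommand{\abar}{\bar{a}}
\newcommand{\bbar}{\bar{b}}
\newcommand{\cbar}{\bar{c}}
\newcommand{\xbar}{\bar{x}}
\newcommand{\ybar}{\bar{y}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\NP}{\ensuremath{\mathsf{NP}}}
\newcommand{\FP}{\ensuremath{\mathsf{FP}}}
\newcommand{\numP}{\ensuremath{\mathsf{\#P}}}
\newcommand{\FPnumP}{\ensuremath{\mathsf{FP}^{\mathsf{\#P}}}}
\newcommand{\numCSP}{\ensuremath{\mathrm{\#CSP}}}
\newcommand{\transp}{^{\mathrm{T}}}
\newcommand{\smat}[1]{\bigl(\begin{smallmatrix}#1\end{smallmatrix}\bigr)}

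\title{The Complexity of Bounded-Degree \#CSP\\
       with Mixed Signs and Complex Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
    We classify weighted counting constraint satisfaction problems on
    instances of bounded degree, for every finite domain and arbitrary
    algebraic weights.  Call a set $\Gamma$ of weight functions
    \emph{absolutely balanced} if, whenever a function defined by a
    $\Gamma$-gadget is arranged as a matrix, the absolute values of its
    entries form a block-rank-1 matrix.  For such $\Gamma$, the partition
    function can be computed in polynomial time.  For every other
    $\Gamma$, computing it is \FPnumP-complete even when no variable
    occurs more than $\Delta$ times, where $\Delta$ depends only on the
    size $q$ of the domain.  We can take $\Delta=q^6$ for real weights of
    either sign, and $\Delta=\max\{q^6,3q^q\}$ for complex weights.  The
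    bound must grow at least linearly with $q$, even for real weights,
    unless \numP{} functions are computable in polynomial time.  Beyond
    the Boolean domain, bounded-degree dichotomies were previously known
    for non-negative functions and for a single symmetric binary
    function.  We also show that absolute balance is equivalent to the
    existence of a single automorphism, which places the problem of
    recognizing the tractable cases in \NP.
\end{abstract}


\section{Introduction}

This paper proves a dichotomy for the partition functions of weighted
constraint satisfaction problems in which each variable may be used only
a bounded number of times.  The domain is any finite set, and the weights
may be negative or complex.

Bulatov, Dyer, Goldberg, Jalsenius and Richerby~\cite{BDGJR} classified
the problems with Boolean domain and rational weights of mixed signs.
Cai and Chen~\cite{CC} later obtained a dichotomy for all finite domains
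and complex weights, and Liu and Meng~\cite{LM} have recently shown that
it is decidable.  The hardness proofs in these dichotomies use instances
in which variables occur arbitrarily often.  They therefore leave open
the possibility that cancellation makes some hard problem easy on
instances of each fixed degree.

We show that this never happens.  Moreover, the degree at which hardness
sets in is bounded by a function of the domain size alone, whatever the
number, the arities and the values of the weight functions.  For real
weights this function is a polynomial.  The proof rests on a new form of
the tractability criterion, which refers only to absolute values and can
be expressed by one polynomial identity of degree six.


\subsection{Weighted \#CSP}

Let $D$ be a finite \emph{domain} of size $q\geq 2$.  A \emph{constraint
language} $\Gamma$ is a finite set of functions $f\colon D^r\to\mathbb{C}$,
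of arities $r\geq1$, whose values are algebraic.  It is \emph{real} if all
these values are real.  An \emph{instance} $I$ consists of a finite set
$V$ of variables and a finite multiset $C$ of \emph{constraints}
$f(v_1,\dots,v_r)$, where $f\in\Gamma$ and $v_1,\dots,v_r\in V$ need not
be distinct.  The problem $\numCSP(\Gamma)$ asks for the \emph{partition
function}
\begin{equation*}
    Z(I)=\sum_{\sigma\colon V\to D}\;\prod_{f(v_1,\dots,v_r)\in C}
             f(\sigma(v_1),\dots,\sigma(v_r))\,.
\end{equation*}
We call $\sigma$ a \emph{configuration} and the product its \emph{weight}.

An \emph{occurrence} of a variable is a position in a constraint that it
occupies.  The \emph{degree} of a variable is its number of occurrences.
We write $\numCSP_\Delta(\Gamma)$ for the restriction of $\numCSP(\Gamma)$
to instances in which all degrees are at most~$\Delta$.


\subsection{Related work}

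Our starting point is the following theorem.  A Boolean function is
\emph{pure affine of degree at most two} if it is a constant multiple of
$(-1)^sg$, where $s$ is a polynomial of degree at most two over
$\mathrm{GF}(2)$ and $g$ is the indicator function of an affine relation.
It is of \emph{product type of degree at most one} if it is a product of
rational unary functions, equalities and disequalities.

\begin{theorem}[{\cite[Theorem~9]{BDGJR}}]
\label{thm:boolean}
    Let $\Gamma$ be a rational-valued language over $\{0,1\}$.  Then
    $\numCSP(\Gamma)\in\FP$ if all its functions are pure affine of degree
    at most two, or if all are of product type of degree at most one.  For
    any other such language, $\numCSP(\Gamma)$ is \FPnumP-complete.
\end{theorem}

Cai, Lu and Xia~\cite{CLX} extended this to complex weights, and showed
that degree three suffices for hardness on the Boolean domain.

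On general domains, the dichotomy for relations is due to
Bulatov~\cite{Bul}, and Dyer and Richerby~\cite{DR} made it effective.
Cai, Chen and Lu~\cite{CCL} treated non-negative weights, where the
criterion is that every definable matrix is block-rank-1.  For complex
weights, Cai and Chen~\cite{CC} showed that $\numCSP(\Gamma)$ is in \FP{}
if three conditions hold and is \numP-hard otherwise.  Liu and
Meng~\cite{LM} proved that one of these conditions, Block Orthogonality,
implies the other two.  They also gave a procedure for deciding it, with
no bound claimed on the running time.

Less is known for bounded degree on general domains.  For a single
symmetric binary function, hardness on graphs of bounded degree was proved
by Dyer and Greenhill~\cite{DG} for weights in $\{0,1\}$, by Govorov, Cai
and Dyer~\cite{GCD} for non-negative weights, and by Cai and
Govorov~\cite{CG} for complex weights.  Cai and Szabo~\cite{CS} proved it
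for arbitrary languages of non-negative functions.  The degree bound in
these theorems is allowed to depend on the functions.

Theorem~\ref{thm:main} below gives a bounded-degree dichotomy that covers
all these classes of languages, as well as the languages with negative or
complex values that they omit, and its bound depends only on $q$.
Proposition~\ref{prop:test} improves the decidability result of~\cite{LM}
to membership in \NP{} for weights in $\mathbb{Q}(\mathrm{i})$.

We do not recover two refinements that are known in special cases: the
bound of three for $q=2$, and the restriction to simple graphs in~\cite{CG}.
Neither extends to all languages.  For the first, see
Proposition~\ref{prop:lower}.  For the second, the following example shows
that repeated constraints must be allowed.

\begin{example}
    Let $D=\{0,1\}\times\{-1,1\}$ and $\Gamma=\{f,u\}$, where
    \begin{equation*}
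        f((a,s),(b,t))=(-1)^{ab}\qquad\text{and}\qquad u(a,s)=s\,2^a.
    \end{equation*}
    Consider an instance without repeated constraints.  If it uses $u$,
    then summing over the sign of the variable concerned gives $Z=0$.  If
    it does not, then $Z$ can be computed by Theorem~\ref{thm:boolean}.
    However, $u^2$ is the weight $4^a$, and the Boolean functions
    $(-1)^{ab}$ and $4^a$ together form a hard language, by the same
    theorem.
\end{example}

Several of our tools are borrowed.  Replacing a variable of high degree by
a cycle, and interpolating over the lengths of paths, is the method
of~\cite{DG,GCD}.  Lemma~\ref{lem:vandermonde} is a form of the
``Vandermonde argument'' of~\cite{CG}.  The use of powers of the domain to
make polynomial identities linear comes from~\cite{DR,CCL} and is also
used in~\cite{LM}.  The main new steps are the proof that absolute values
alone determine tractability, and the use of splitting
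(Lemma~\ref{lem:split}) to bound the degrees of all the gadgets needed for
hardness.


\subsection{Complexity}

The language is fixed, except in Proposition~\ref{prop:test}, so all
arithmetic is carried out exactly in a fixed number field.  Reductions are
polynomial-time Turing reductions.  A configuration's weight is determined
by how many constraints take each of the finitely many values of $\Gamma$.
Counting configurations according to these numbers shows that
$\numCSP(\Gamma)\in\FPnumP$.  Hence $\numCSP_\Delta(\Gamma)$ is
\FPnumP-complete whenever it is \numP-hard.


\subsection{Organization of the paper}

Section~\ref{sec:notation} defines gadgets and absolute balance.
Section~\ref{sec:dichotomy} states the dichotomy, proves its
polynomial-time case, and discusses the criterion and the degree bound.
The rest of the paper concerns hardness.  Section~\ref{sec:reductions}
collects the reductions we need.  Section~\ref{sec:witness} shows that a
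failure of absolute balance is visible in a gadget of low degree, and
Section~\ref{sec:connectors} constructs gadgets of low degree that can take
the place of equality.  These are combined in Section~\ref{sec:proof}.


\section{Some notation}
\label{sec:notation}

Tuples are written $\abar$, $\xbar$ and so on, and $z^*$ is the complex
conjugate of $z$.  For a matrix $A$, we write $|A|$ for the matrix of
absolute values of its entries.  The \emph{support} of a vector is the set
of positions where it is non-zero.  We write $[\,\cdot\,]$ for the
indicator of a condition.

A \emph{gadget} is an instance together with a non-empty list of distinct
variables, its \emph{terminals}.  The other variables are \emph{internal}.
The gadget \emph{defines} the function that maps an assignment of the
terminals to the total weight of the configurations extending it.  Let
$\calW_\Gamma$ be the set of functions defined by gadgets over $\Gamma$.
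This set is closed under taking products, under permuting and identifying
arguments, and under summing over some of the arguments.


\subsection{Absolutely balanced languages}

A non-negative matrix is \emph{block-rank-1} if any two of its rows are
proportional or have disjoint supports.  If the arguments of a function $F$
are divided into two non-empty lists $\xbar$ and $\ybar$, we regard
$F(\xbar,\ybar)$ as a matrix with rows indexed by the values of $\xbar$
and columns by the values of $\ybar$.

\begin{definition}
    A language $\Gamma$ is \emph{absolutely balanced} if
    $|F(\xbar,\ybar)|$ is block-rank-1 for every $F\in\calW_\Gamma$ and
    every such division of its arguments.
\end{definition}

Absolute values are taken only after the internal variables have been
summed out, so the definition is sensitive to cancellation.

\begin{example}
    Every value of the Boolean function $(-1)^{xyz}$ has absolute value
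    one.  Summing over $z$ gives the matrix $\smat{2&2\\2&0}$, so this
    function does not form an absolutely balanced language.
\end{example}

\begin{lemma}
\label{lem:identity}
    For a complex matrix $A$, the matrix $|A|$ is block-rank-1 if, and only
    if, for all rows $a,a'$ and columns $b,b'$,
    \begin{equation}
    \label{eq:balance}
        A(a,b)A(a,b')
        \bigl(|A(a,b)A(a',b')|^2-|A(a,b')A(a',b)|^2\bigr)=0\,.
    \end{equation}
\end{lemma}
\begin{proof}
    If rows $a$ and $a'$ of $|A|$ are proportional, the bracket vanishes.
    If they have disjoint supports and $A(a,b)A(a,b')\neq0$, then
    $A(a',b)=A(a',b')=0$ and the bracket vanishes again.  Conversely,
    suppose that \eqref{eq:balance} holds and that both rows are non-zero
    in column $b$.  Then $|A(a',b')/A(a,b')|=|A(a',b)/A(a,b)|$ for every
    $b'$ in the support of row $a$.  Exchanging $a$ and $a'$ shows that the
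    supports are equal, so the two rows of $|A|$ are proportional.
\end{proof}

A failure of \eqref{eq:balance} persists if rows and columns are multiplied
by non-zero scalars, or if all entries are raised to the same positive
integer power.

We can make \eqref{eq:balance} linear by enlarging the domain.  For
$F\colon D^r\to\mathbb{C}$, define $\widehat F\colon (D^6)^r\to\mathbb{C}$ by
\begin{equation*}
    \widehat F(z_1,\dots,z_r)=\prod_{i=1}^4F(z_{1i},\dots,z_{ri})
                              \prod_{i=5}^6F(z_{1i},\dots,z_{ri})^*,
\end{equation*}
and let $\widehat\Gamma=\{\widehat f\mid f\in\Gamma\}$.  If a gadget over
$\Gamma$ defines $F$, then the same gadget over $\widehat\Gamma$ defines
$\widehat F$, because the sum over internal variables factorizes into six
sums.  Put
\begin{align*}
    \alpha(a,a')&=(a,a,a,a',a,a')\,,\\
    \beta(b,b')&=(b,b',b,b',b,b')\,,\\
    \gamma(b,b')&=(b,b',b',b,b',b)\,,
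\end{align*}
and apply these maps to pairs of tuples coordinate by coordinate.  For the
matrix $F(\xbar,\ybar)$, equation~\eqref{eq:balance} then reads
\begin{equation}
\label{eq:linear}
    \widehat F\bigl(\alpha(\abar,\abar'),\beta(\bbar,\bbar')\bigr)
    -\widehat F\bigl(\alpha(\abar,\abar'),\gamma(\bbar,\bbar')\bigr)=0\,.
\end{equation}


\subsection{Exponential sums}

If $\theta_1,\dots,\theta_T$ are distinct and non-zero, and
$\sum_jc_j\theta_j^n=0$ for $n=1,\dots,T$, then every $c_j$ is zero, since
the Vandermonde matrix is invertible.  We use this fact mostly in the
following form.

\begin{lemma}
\label{lem:vandermonde}
    Let $z_1,\dots,z_t\in\mathbb{C}$, and let $\Phi$ be a complex polynomial
    such that $\Phi(z_1^n,\dots,z_t^n)=0$ for all $n\geq1$.  Let $\varphi$
    be a homomorphism from the multiplicative group generated by the
    non-zero $z_i$ to $\mathbb{C}\setminus\{0\}$, and put $\varphi(0)=0$.
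    Then $\Phi(\varphi(z_1),\dots,\varphi(z_t))=0$.
\end{lemma}
\begin{proof}
    Monomials that involve some $z_i=0$ contribute to neither expression.
    Group the others by their value $\theta$ at $(z_1,\dots,z_t)$, and let
    $c_\theta$ be the sum of the coefficients in each group.  Then
    $\sum_\theta c_\theta\theta^n=0$ for all $n\geq 1$, so every $c_\theta$
    is zero.  Thus $\sum_\theta c_\theta\varphi(\theta)=0$, as required.
\end{proof}

In particular, $\varphi$ may be complex conjugation.  This lets us reason
about Hermitian inner products although $\Gamma$ need not contain the
conjugates of its functions.


\section{The dichotomy}
\label{sec:dichotomy}

We can now state the main theorem.  In this section we prove its
polynomial-time case, show how to test its criterion, and show that the
degree bound has to grow with the domain.

\begin{theorem}
\label{thm:main}
    Let $\Gamma$ be a constraint language over a domain of size $q\geq2$,
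    and let
    \begin{equation*}
        \Delta=\begin{cases}
                   q^6 & \text{if $\Gamma$ is real,}\\
                   \max\{q^6,3q^q\} & \text{otherwise.}
               \end{cases}
    \end{equation*}
    If $\Gamma$ is absolutely balanced, then $\numCSP(\Gamma)$ is in \FP.
    If it is not, then $\numCSP_\Delta(\Gamma)$ is \FPnumP-complete.
\end{theorem}
\begin{proof}
    The first statement is Lemma~\ref{lem:easy} and the second follows from
    Lemma~\ref{lem:hard}.
\end{proof}


\subsection{The polynomial-time case}

We use the algorithm of Cai and Chen, whose hypothesis is stated in terms
of \emph{purification}.  Given finitely many functions, one chooses
$g_1,\dots,g_t$, multiplicatively independent, such that each non-zero value
has the form $\zeta g_1^{k_1}\cdots g_t^{k_t}$ with $\zeta$ a root of unity
and the $k_i$ integers.  One then replaces the $g_i$ by distinct primes, and
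rescales each function by a positive constant.  Ignoring the rescaling,
which does not affect what follows, purification applies to all values a
multiplicative map $\psi$ that fixes zero and the roots of unity.  For
non-zero $z$ and $z'$, we have $|\psi(z)|=|\psi(z')|$ exactly when $z/z'$ is
a root of unity.

A language $\Gamma$ satisfies \emph{Block Orthogonality} if the following
holds after purifying any finite set of functions in $\calW_\Gamma$.  Regard
any one of them, of arity at least two, as a matrix whose columns are
indexed by its last argument.  Then any two non-zero rows $u$ and $v$ have
disjoint supports, or are proportional, or are such that $|u|$ and $|v|$ are
proportional and $\sum_{y\in T}u_yv_y^*=0$ for every level set $T$ of $|u|$.

\begin{theorem}[{\cite[Theorem~1 and Section~3]{CC}, \cite[Theorem~1.1]{LM}}]
\label{thm:algorithm}
    If $\Gamma$ satisfies Block Orthogonality, then $\numCSP(\Gamma)\in\FP$.
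\end{theorem}

In the next two lemmas, $\Gamma$ is absolutely balanced, $F(\xbar,\ybar)$
is in $\calW_\Gamma$, and $u=F(\abar,\cdot)$ and $v=F(\abar',\cdot)$ are two
rows whose supports intersect.  Let $K$ be the number field generated by the
values of $\Gamma$, and let $L\geq2$ be the order of its group of roots of
unity.

\begin{lemma}
\label{lem:roots}
    The rows $u$ and $v$ have the same support $S$.  There are a non-zero
    $c\in K$ and roots of unity $\rho_y\in K$ such that $v_y=c\rho_yu_y$ for
    all $y\in S$.
\end{lemma}
\begin{proof}
    Fix $k\geq1$.  For every $n\geq1$, the function
    \begin{equation*}
        H_n(\xbar,\xbar')=\sum_{\ybar}F(\xbar,\ybar)^kF(\xbar',\ybar)^{kn}
    \end{equation*}
    is in $\calW_\Gamma$.  It therefore satisfies \eqref{eq:balance} with
    rows $\abar,\abar'$ and columns $\abar,\abar'$.  This is a polynomial
    equation, with coefficients independent of $n$, in the $n$th powers of
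    the numbers $u_y$, $v_y$, $u_y^*$ and $v_y^*$.  Apply
    Lemma~\ref{lem:vandermonde} with $\varphi$ equal to conjugation.  We find
    that \eqref{eq:balance} also holds for the Hermitian Gram matrix of the
    entrywise powers $u^k$ and $v^k$.  That is,
    \begin{equation*}
        \|u^k\|^2\,\langle u^k,v^k\rangle
        \bigl(\|u^k\|^4\|v^k\|^4-|\langle u^k,v^k\rangle|^4\bigr)=0\,.
    \end{equation*}
    By the equality case of the Cauchy--Schwarz inequality, $u^k$ and $v^k$
    are orthogonal or proportional.

    Suppose they are orthogonal for all $k\geq1$, so that
    $\sum_y(u_yv_y^*)^k=0$ for all $k\geq 1$.  Lemma~\ref{lem:vandermonde},
    with the trivial homomorphism, shows that the number of $y$ with
    $u_yv_y^*\neq0$ is zero.  This is a contradiction.  Hence $u^k$ and $v^k$
    are proportional for some $k$, and we may take $c=v_y/u_y$ for any one
    $y\in S$.
\end{proof}

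Partition $S$ into \emph{blocks}, putting $y$ and $y'$ in the same block
when $u_y/u_{y'}$ is a root of unity or, equivalently, when
$u_y^L=u_{y'}^L$.

\begin{lemma}
\label{lem:blocks}
    If $u$ and $v$ are not proportional, then $\sum_{y\in T}\rho_y=0$ for
    every block $T$.
\end{lemma}
\begin{proof}
    Following~\cite{CC}, consider the functions
    \begin{equation*}
        H_n(\xbar,\xbar')=\sum_{\ybar}F(\xbar,\ybar)F(\xbar',\ybar)^{nL-1}
        \qquad(n\geq1),
    \end{equation*}
    which are in $\calW_\Gamma$.  Put $S_j=\sum_{y\in S}\rho_y^j(u_y^L)^n$.
    Since $\rho_y^L=1$, the submatrix of $H_n$ with rows and columns
    $\abar,\abar'$ is
    \begin{equation*}
        \begin{pmatrix}
            S_0  & c^{nL-1}S_{-1}\\
            cS_1 & c^{nL}S_0
        \end{pmatrix}.
    \end{equation*}
    If $S_0S_1\neq0$, then Lemma~\ref{lem:roots}, applied to $H_n$, shows that
    $S_1S_{-1}/S_0^2$ is a root of unity in $K$.  So, for all $n\geq1$,
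    \begin{equation}
    \label{eq:torsion}
        S_0S_1\bigl((S_1S_{-1})^L-S_0^{2L}\bigr)=0\,.
    \end{equation}

    The group generated by the numbers $u_y^L$, for $y\in S$, is torsion-free:
    if $g\in K$ and $g^L$ is a root of unity, then so is $g$, and $g^L=1$.
    Being finitely generated, this group has an injective homomorphism
    $\varphi$ into the positive reals.  Put $t_y=\varphi(u_y^L)$.  For
    $k\geq1$, apply Lemma~\ref{lem:vandermonde} to \eqref{eq:torsion} with the
    homomorphism $z\mapsto\varphi(z)^k$.  This replaces $S_0$ by
    $\sum_yt_y^k>0$, $S_1$ by $z_k=\sum_y\rho_yt_y^k$, and $S_{-1}$ by
    $z_k^*$.  Thus $z_k=0$ or $|z_k|=\sum_yt_y^k$.  The second is impossible,
    since the $\rho_y$ are not all equal.  So $z_k=0$ for all $k\geq 1$.  The
    level sets of $t$ are exactly the blocks, and the result follows from the
    invertibility of the Vandermonde matrix.
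\end{proof}

\begin{lemma}
\label{lem:easy}
    If $\Gamma$ is absolutely balanced, then $\numCSP(\Gamma)\in\FP$.
\end{lemma}
\begin{proof}
    We verify Block Orthogonality.  Let $u$ and $v$ be rows as above, and
    let $\psi$ be a purification map.  On $S$ we have
    $\psi(v_y)=\psi(c)\rho_y\psi(u_y)$, so the purified rows have
    proportional absolute values.  If $\rho$ is constant, they are themselves
    proportional.  Otherwise, note that the level sets of $|\psi(u)|$ in $S$
    are the blocks.  If $|\psi(u)|$ has value $h$ on the block $T$, then
    \begin{equation*}
        \sum_{y\in T}\psi(u_y)\psi(v_y)^*=\psi(c)^*h^2\sum_{y\in T}\rho_y^*=0
    \end{equation*}
    by Lemma~\ref{lem:blocks}.  Now apply Theorem~\ref{thm:algorithm}.
\end{proof}


\subsection{Testing the criterion}

An \emph{automorphism} of $\widehat\Gamma$ is a permutation $\pi$ of $D^6$
such that $\widehat f(\pi(z_1),\dots,\pi(z_r))=\widehat f(z_1,\dots,z_r)$
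for all $f\in\Gamma$ and all arguments.  The following test is modelled on
those of~\cite{DR,CCL} for relations and non-negative functions.  Its proof
is a counting argument in the style of Lov\'asz~\cite{Lov}; see~\cite{LM}
for a general isomorphism theorem of this kind.

\begin{proposition}
\label{prop:test}
    A language $\Gamma$ is absolutely balanced if, and only if,
    $\widehat\Gamma$ has an automorphism that fixes every $\alpha(a,a')$ and
    maps every $\beta(b,b')$ to $\gamma(b,b')$.  In particular, suppose that
    $D$ and $\Gamma$ are given as input, with the functions given by their
    full tables of values in $\mathbb{Q}(\mathrm{i})$.  Then deciding whether
    $\Gamma$ is absolutely balanced is in \NP.
\end{proposition}
\begin{proof}
    An automorphism preserves every function defined by a gadget over
    $\widehat\Gamma$.  So one of the stated kind gives \eqref{eq:linear} for
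    all $F\in\calW_\Gamma$.

    Conversely, let $\Gamma$ be absolutely balanced.  Let $\cbar$ list all
    the $\alpha(a,a')$ followed by all the $\beta(b,b')$, and let $\cbar'$ be
    the same list with $\gamma$ in place of $\beta$.  By \eqref{eq:linear},
    every gadget over $\widehat\Gamma$ with $2q^2$ terminals takes the same
    value at $\cbar$ and $\cbar'$.

    This remains true if equality constraints are allowed.  Indeed,
    contracting them leaves a gadget over $\widehat\Gamma$ multiplied by some
    equalities between terminals, and $c_i=c_j$ exactly when $c'_i=c'_j$.  To
    see the latter, note that $\alpha$, $\beta$ and $\gamma$ are injective,
    and that each of the equations $\alpha(a,a')=\beta(b,b')$ and
    $\alpha(a,a')=\gamma(b,b')$ says that $a=a'=b=b'$.

    Let $N(\xbar)$ be the number of automorphisms that map $\cbar$ to $\xbar$.
    Take a variable $v_z$ for each $z\in D^6$.  The map $z\mapsto v_z$ is
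    counted by $N(\xbar)$ exactly when
    \begin{itemize}
    \item $[v_z=v_{z'}]=0$ for all $z\neq z'$,
    \item $\widehat f(v_{z_1},\dots,v_{z_r})=\widehat f(z_1,\dots,z_r)$ for all
          $f\in\Gamma$ and $z_1,\dots,z_r\in D^6$, and
    \item $[v_{c_i}=x_i]=1$ for all $i$.
    \end{itemize}
    Each of these conditions prescribes the value of one constraint.
    Constraints have finite range, so the indicator of the condition is a
    polynomial in that value.  Multiplying these polynomials, expanding, and
    summing over the $v_z$ expresses $N$ as a linear combination of functions
    defined by gadgets with equality.  Hence $N(\cbar')=N(\cbar)\geq1$.

    Finally, the table of $\widehat f$ has $(q^r)^6$ entries, so an
    automorphism can be verified in polynomial time.
\end{proof}


\subsection{The size of the degree bound}

The next result shows that, unless $\FP=\FPnumP$, the best bound for real
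languages lies between $\lfloor q/2\rfloor$ and $q^6$.  Whether a polynomial
bound holds for complex languages is a question that we leave open.

\begin{proposition}
\label{prop:lower}
    Let $q\geq4$ and $s=\lfloor q/2\rfloor$.  There is a real symmetric binary
    function $f$ on a domain of size $q$ such that $\{f\}$ is not absolutely
    balanced but $\numCSP_{s-1}(\{f\})\in\FP$.
\end{proposition}
\begin{proof}
    Let $g_0(t)=(t-1)\cdots(t-s)$ and $g_1(t)=g_0(t)+\varepsilon$, where the
    rational $\varepsilon>0$ is small enough that $g_1$ has $s$ positive real
    roots.  Let $\lambda_{a,1},\dots,\lambda_{a,s}$ be the roots of $g_a$, and
    put $w_d(a)=\sum_i\lambda_{a,i}^d$.  By Newton's identities,
    $w_d(0)=w_d(1)$ for $1\leq d<s$, but $w_s(0)\neq w_s(1)$.  On
    $\{0,1\}\times\{1,\dots,s\}$, define
    \begin{equation*}
        f((a,i),(b,j))=(-1)^{ab}\lambda_{a,i}\lambda_{b,j}\,.
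    \end{equation*}
    If $q$ is odd, add one more element, on which $f$ vanishes.

    Consider an instance in which all degrees are less than $s$.  Variables of
    degree zero contribute a factor $q$ each.  For a variable of degree
    $d\geq1$, summing over its second coordinate gives the constant $w_d(0)$.
    What remains is a Boolean instance for the function $(-1)^{ab}$, which is
    tractable by Theorem~\ref{thm:boolean}.

    On the other hand, consider $\sum_z\prod_{k=1}^sf(z,x_k)$, with rows
    indexed by $x_1$.  Up to scaling of rows and columns, it has the submatrix
    \begin{equation*}
        \begin{pmatrix}
            w_s(0)+w_s(1) & w_s(0)-w_s(1)\\
            w_s(0)-w_s(1) & w_s(0)+w_s(1)
        \end{pmatrix}.
    \end{equation*}
    Since $w_s(0)$ and $w_s(1)$ are positive and distinct, this violates
    \eqref{eq:balance}.
\end{proof}


\section{Useful reductions}
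\label{sec:reductions}

This section contains the three tools used in the proof of hardness.


\subsection{Splitting}

To \emph{split} a variable of a gadget is to move some, but not all, of its
occurrences to a new internal variable.  A \emph{splitting} of a gadget is
the result of any number of such steps.  A terminal never gains occurrences
in this way, and never loses all of them.

\begin{lemma}
\label{lem:split}
    Let a gadget over a domain $E$ of size $N$ define a function $F$, and let
    $\Lambda$ be a linear functional with $\Lambda(F)\neq0$.  Then the gadget
    has a splitting in which every variable has degree at most $N$, and which
    defines a function $F'$ with $\Lambda(F')\neq0$.
\end{lemma}
\begin{proof}
    No $N+1$ elements $z_0,\dots,z_N$ of $E$ are distinct.  M\"obius inversion
    in the lattice of partitions $\Pi$ of $\{0,\dots,N\}$ therefore gives the
    classical identity
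    \begin{equation*}
        0=[z_0,\dots,z_N\text{ are distinct}]
         =\sum_\Pi\mu_\Pi\,[z_i\text{ is constant on each part of }\Pi]\,.
    \end{equation*}
    The partition with a single part has coefficient $(-1)^NN!\neq0$
    (see~\cite[Section~3.10]{Sta}).  So $[z_0=\dots=z_N]$ is a linear
    combination of the indicators belonging to partitions with at least two
    parts.

    Suppose that a variable $v$ has degree greater than $N$.  Divide its
    occurrences into $N+1$ non-empty groups.  Leave one group on $z_0=v$, move
    the others to new internal variables $z_1,\dots,z_N$, and multiply the
    weight by $[z_0=\dots=z_N]$.  This does not change $F$.  Substituting the
    linear combination above, and merging the variables in each part of $\Pi$,
    expresses $F$ as a linear combination of functions defined by splittings
    in which $v$ has been split at least once.  On one of these, $\Lambda$ is
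    non-zero.

    Repeat the argument with that splitting.  Each round increases the number
    of variables of positive degree and preserves the total number of
    occurrences, so the process terminates.
\end{proof}


\subsection{Proportional domain elements}
\label{sec:twins}

An occurrence in position $j$ of a constraint that uses $f$ has \emph{type}
$\tau=(f,j)$.  Fix such a type, where $f$ has arity $r$ and is not
identically zero.  For $a\in D$, let $u_a$ be the vector, indexed by
$D^{r-1}$, obtained by fixing the $j$th argument of $f$ to be $a$.

Group the elements $a$ with $u_a\neq0$ into classes whose vectors are
proportional, and let $P\subseteq D$ contain one representative of each
class.  If $u_a\neq0$, write $u_a=\lambda_au_{p(a)}$, where $p(a)\in P$ and
$\lambda_a\neq0$.  For $d\geq1$ and $p\in P$, put
\begin{equation*}
    w_d(p)=\sum_{a:\,p(a)=p}\lambda_a^d\,,
\end{equation*}
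and let $W_d$ be the $P\times P$ diagonal matrix with these entries.  All
these objects depend on $\tau$.

\begin{lemma}
\label{lem:twins}
    Suppose a variable has degree $d\geq1$ and all its occurrences have type
    $\tau$.  A configuration that gives it a value $a$ with $u_a=0$ has weight
    zero.  If $u_a\neq0$, then changing its value from $p(a)$ to $a$
    multiplies the weight by $\lambda_a^d$.  Consequently, summation of this
    variable over $D$ may be replaced by summation over $p\in P$ with the extra
    factor $w_d(p)$.
\end{lemma}
\begin{proof}
    The variable appears exactly once in each of $d$ constraints.  When its
    value is $a$, each of these constraints evaluates to an entry of $u_a$, at
    a position determined by the other variables.
\end{proof}


\subsection{Matrix techniques}

For a matrix $C$ indexed by $X\times Y$, and a bipartite multigraph $G$ with
given sides $U$ and $V$ and no isolated vertices, let
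\begin{equation*}
    Z_C(G)=\sum_{\xi\colon U\to X}\;\sum_{\eta\colon V\to Y}\;
           \prod_{uv\in E(G)}C(\xi(u),\eta(v))\,.
\end{equation*}

\begin{lemma}
\label{lem:matrix}
    If $C$ has algebraic entries and $|C|$ is not block-rank-1, then computing
    $Z_C$ is \numP-hard.
\end{lemma}
\begin{proof}
    Cai and Chen~\cite[Lemma~3]{CC} deduce the following from the theorem of
    Bulatov and Grohe~\cite{BG}: if $A$ is a square algebraic matrix and $|A|$
    is not block-rank-1, then $\numCSP(\{A\})$ is \numP-hard, where $A$ is
    viewed as a binary function.  Apply this to $A=\smat{0&C\\0&0}$, indexed by
    the disjoint union of $X$ and $Y$.  An instance has value zero if some
    variable occurs in both positions.  Otherwise, after isolated variables are
    removed, it is an instance of $Z_C$.
\end{proof}

No bound on the degrees of $G$ is asserted here.  The reduction in
Section~\ref{sec:proof} will accept arbitrary $G$.


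\section{Unbalanced gadgets of low degree}
\label{sec:witness}

The definition of absolute balance places no limit on the degrees in a
gadget.  We show that it is enough to consider degrees up to $q^6$.

\begin{lemma}
\label{lem:witness}
    If $\Gamma$ is not absolutely balanced, then some gadget over $\Gamma$
    defines a function $B(\xbar,\ybar)$ such that $|B|$ is not block-rank-1,
    every terminal has degree exactly one, and every internal variable has
    degree at most $q^6$.
\end{lemma}
\begin{proof}
    Take a gadget whose function violates \eqref{eq:balance} at rows
    $\abar,\abar'$ and columns $\bbar,\bbar'$.  Replace each terminal of
    degree $d\geq0$ by $d$ terminals of degree one, on the same side of the
    division, and repeat the corresponding entries of the four tuples $d$
    times.  The four matrix entries are unchanged, so \eqref{eq:balance} still
    fails.  Neither side has become empty, since \eqref{eq:balance} holds
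    whenever its two rows, or its two columns, coincide.

    Now regard the gadget as one over $\widehat\Gamma$, whose domain has size
    $q^6$.  The left-hand side of \eqref{eq:linear} is a linear functional of
    the function it defines, and is non-zero.  Lemma~\ref{lem:split} gives a
    splitting with all degrees at most $q^6$ on which this functional is still
    non-zero.  Terminals of degree one cannot be split.  Read over $\Gamma$,
    this splitting is the required gadget.
\end{proof}


\section{Connectors}
\label{sec:connectors}

To use the gadget of Lemma~\ref{lem:witness} on graphs of large degree, we
need a way to force many variables to agree.  Each terminal of that gadget
has a single type, so it is enough to do this for one type at a time, and
only up to proportionality.  Fix a type $\tau=(f,j)$, with $f$ not identically
zero, and use the notation of Section~\ref{sec:twins}.  Let $s=|P|\leq q$.

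A \emph{$\tau$-gadget} is a gadget with two terminals, of degrees $m,m'\geq1$,
in which every occurrence of a terminal has type $\tau$.  If it defines the
$D\times D$ matrix $M$, we write $M_P$ for the submatrix indexed by
$P\times P$.  We call it a \emph{connector} if $M_PW_{m+m'}$ is invertible.
The aim of this section is the following lemma, in which $\Delta$ is as in
Theorem~\ref{thm:main}.

\begin{lemma}
\label{lem:connector}
    There are a connector of type $\tau$, with terminal degrees $m$ and $m'$,
    and an integer $e\geq1$, such that $W_{m+m'+e}$ is invertible,
    $m+m'+e\leq\Delta$, and every internal variable has degree at most
    $\Delta$.
\end{lemma}

We first express the property of being a connector without reference to the
degrees $m$ and $m'$.  We then find a connector with no control on degrees,
and finally apply splitting.

For a $D\times D$ matrix $M$, let $\epsilon_s(M)$ be the sum of its principal
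$s\times s$ minors.  Equivalently, $\epsilon_s(M)$ is the $s$th elementary
symmetric function of the eigenvalues of $M$.

\begin{lemma}
\label{lem:minors}
    If a $\tau$-gadget defines $M$, then $\epsilon_s(M)=\det(M_PW_{m+m'})$.
\end{lemma}
\begin{proof}
    Let $U_d$ be the $D\times P$ matrix whose $(a,p)$ entry is $\lambda_a^d$ if
    $u_a\neq0$ and $p(a)=p$, and is zero otherwise.  By Lemma~\ref{lem:twins},
    $M=U_mM_PU_{m'}\transp$.  So $M$ has the same non-zero eigenvalues, with
    multiplicities, as the $s\times s$ matrix
    $M_PU_{m'}\transp U_m=M_PW_{m+m'}$.
\end{proof}

For $n\geq1$, consider
\begin{equation*}
    M_n(x,x')=\Bigl(\sum_{\ybar\in D^{r-1}}u_x(\ybar)\,u_{x'}(\ybar)^n\Bigr)^s.
\end{equation*}
This is defined by a $\tau$-gadget with $s$ disjoint tuples of $r-1$ internal
variables, each tuple being used in one constraint with $x$ and in $n$
constraints with $x'$.  The terminals have degrees $s$ and $sn$, and the
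internal variables have degree $n+1$.

\begin{lemma}
\label{lem:gram}
    For some $n\geq1$, we have $\epsilon_s(M_n)\neq0$.  If $\Gamma$ is real,
    this holds for $n=1$.
\end{lemma}
\begin{proof}
    Let $H(a,a')=\langle u_a,u_{a'}\rangle^s$ be the Hermitian Gram matrix of
    the tensor powers $u_a^{\otimes s}$.  We claim that $H$ has rank $s$.  Each
    of these tensors is a multiple of $u_p^{\otimes s}$ for some $p\in P$, so
    we must show that the latter are linearly independent.

    Fix $p\in P$.  For each of the $s-1$ other representatives $p'$, choose a
    linear form that vanishes on $u_{p'}$ but not on $u_p$.  Choose one further
    form that does not vanish on $u_p$.  The tensor product of these $s$ forms
    is non-zero on $u_p^{\otimes s}$ and zero on every other
    $u_{p'}^{\otimes s}$.  This proves the claim.

    Since $H$ is positive semidefinite of rank $s$, we have $\epsilon_s(H)>0$.
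    If $\Gamma$ is real, then $M_1=H$.  In general, $\epsilon_s(M_n)$ is a fixed
    polynomial in the numbers $u_a(\ybar)^n$.  If it vanished for every
    $n\geq1$, then Lemma~\ref{lem:vandermonde}, with $\varphi$ equal to
    conjugation, would give $\epsilon_s(H)=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:connector}]
    Suppose first that $\Gamma$ is real.  By Lemmas~\ref{lem:minors}
    and~\ref{lem:gram}, the gadget for $M_1$ is a connector.  It has $m=m'=s$
    and its internal variables have degree two.  Take $e=2$.  The $\lambda_a$
    are real and non-zero, so every $w_{2s+2}(p)$ is positive.  Also,
    $2s+2\leq q^6$.

    In general, start from a gadget for some $M_n$ with $\epsilon_s(M_n)\neq0$.
    For any matrix $M$,
    \begin{equation*}
        \epsilon_s(M)=\frac1{s!}\sum_{\abar\in D^s}\;\sum_{\pi\in S_s}
            \operatorname{sgn}(\pi)\prod_{i=1}^sM(a_i,a_{\pi(i)})\,,
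    \end{equation*}
    which is a linear functional of $M^{\otimes s}$.  If a gadget defines $M$,
    then the same gadget defines $M^{\otimes s}$ over the domain $D^s$ when $f$
    is replaced by its $s$-fold tensor power.  So Lemma~\ref{lem:split} gives a
    splitting, with all degrees at most $q^s\leq q^q$, whose matrix $M$ over $D$
    satisfies $\epsilon_s(M)\neq0$.  A splitting of a $\tau$-gadget is a
    $\tau$-gadget, so this is a connector by Lemma~\ref{lem:minors}.  Let $m$
    and $m'$ be the degrees of its terminals.

    It remains to choose $e$.  Expanding the product
    \begin{equation*}
        \Psi(e)=\prod_{p\in P}w_{m+m'+e}(p)
    \end{equation*}
    gives a sum of $T$ terms of the form $c\,\theta^e$ with $\theta\neq0$, where
    $T$ is the product of the sizes of the classes.  In particular,
    $T\leq2^q$.  We have $\Psi(0)\neq0$ because $W_{m+m'}$ is invertible.  By
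    the invertibility of the Vandermonde matrix, $\Psi(e)\neq0$ for some $e$
    with $1\leq e\leq T$.  Finally, $m+m'+e\leq2q^q+2^q\leq3q^q$.
\end{proof}


\section{Proving the dichotomy}
\label{sec:proof}

We complete the proof of Theorem~\ref{thm:main} by joining copies of the
unbalanced gadget with paths of connectors.  Interpolation then shrinks these
paths to length zero, where they enforce equality.

\begin{lemma}
\label{lem:hard}
    If $\Gamma$ is not absolutely balanced, then $\numCSP_\Delta(\Gamma)$ is
    \numP-hard, where $\Delta$ is as in Theorem~\ref{thm:main}.
\end{lemma}
\begin{proof}
    Let $B$ be given by Lemma~\ref{lem:witness}.  Number its terminals
    $1,\dots,t$, so that the first $\ell$ index the rows.  Let $\tau_i$ be the
    type of the single occurrence of terminal $i$.  Since $B\neq0$, the function
    in this type is not identically zero.  Write $P_i$ and $w_{i,d}$ for the
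    representatives and weights that belong to $\tau_i$.

    Apply Lemma~\ref{lem:connector} to each $\tau_i$.  Let $d_i$ be the sum of
    the terminal degrees of the resulting connector, and let $e_i$ be the
    accompanying integer.  Let $A_i$ be the connector's matrix restricted to
    $P_i\times P_i$, and let $R_i$ be the diagonal matrix with entries
    $w_{i,d_i}(p)$.  Then $A_iR_i$ is invertible and
    \begin{equation*}
        h_i(p)=w_{i,d_i+e_i}(p)/w_{i,d_i}(p)
    \end{equation*}
    is defined and non-zero for all $p\in P_i$.  Let $e$ be a positive common
    multiple of the $e_i$.  It does not matter how large $e$ is, since it will
    not affect any degree.

    Put $X=P_1\times\dots\times P_\ell$ and $Y=P_{\ell+1}\times\dots\times P_t$,
    and define an $X\times Y$ matrix by
    \begin{equation*}
        C(p_1,\dots,p_t)=B(p_1,\dots,p_t)^e\prod_{i=1}^th_i(p_i)^{e/e_i}.
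    \end{equation*}
    A violation of \eqref{eq:balance} by $B$ involves only non-zero rows and
    columns.  By Lemma~\ref{lem:twins}, replacing the entries of their indices
    by representatives only multiplies these rows and columns by non-zero
    scalars.  So the restriction of $B$ to $X\times Y$ violates
    \eqref{eq:balance}, and hence so does $C$.  By Lemmas~\ref{lem:identity}
    and~\ref{lem:matrix}, it suffices to reduce the computation of $Z_C$ to
    $\numCSP_\Delta(\Gamma)$.

    Let $G$ be an input for $Z_C$, with sides $U$ and $V$ and at least one edge.
    For $k\geq1$, construct an instance $I_k$ as follows.
    \begin{enumerate}
    \item For each edge of $G$, take $e$ disjoint copies of the gadget for $B$.
          For each $i$, divide the $e$ copies of terminal $i$ into $e/e_i$ groups
          of size $e_i$, and merge each group into one variable.  Call these
          variables the \emph{$i$-ports} of the edge.
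    \item For each $u\in U$ and each $i\leq\ell$, arrange the $i$-ports of all
          edges at $u$ in a directed cycle, which may have length one.  Do the
          same for each $v\in V$ and each $i>\ell$.  Call the arcs of these
          cycles \emph{$i$-links}.
    \item Replace each $i$-link by a path of $k$ connectors of type $\tau_i$,
          identifying the second terminal of each with the first terminal of the
          next.
    \end{enumerate}
    An $i$-port lies on one incoming and one outgoing link, so it has degree
    $d_i+e_i$.  A variable where two consecutive connectors of a path meet has
    degree $d_i$.  All occurrences of these variables have type $\tau_i$.  Every
    other variable is internal to a connector or to a copy of the gadget for
    $B$.  Thus $I_k$ is an instance of $\numCSP_\Delta(\Gamma)$, of size
    $O(k|E(G)|)$.

    By Lemma~\ref{lem:twins}, the function defined by a path of $k$ connectors,
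    restricted to $P_i\times P_i$, is
    \begin{equation*}
        A_iR_iA_i\cdots R_iA_i=(A_iR_i)^kR_i^{-1}=:Q_{i,k}\,.
    \end{equation*}
    Applying the same lemma to the ports gives $Z(I_k)=\zeta(k)$, where
    \begin{equation}
    \label{eq:zeta}
        \zeta(k)=\sum_\sigma B(\sigma)\prod_{i=1}^t\;
            \prod_{i\text{-ports }z}w_{i,d_i+e_i}(\sigma(z))
            \prod_{i\text{-links }(z,z')}Q_{i,k}(\sigma(z),\sigma(z'))\,.
    \end{equation}
    Here $\sigma$ assigns an element of $P_i$ to each $i$-port, and $B(\sigma)$
    is the product of the values of all the copies of $B$.

    Formula~\eqref{eq:zeta} also makes sense for $k=0$, with $Q_{i,0}=R_i^{-1}$.
    This matrix is diagonal, so a non-zero term of $\zeta(0)$ has $\sigma$
    constant on every cycle.  Such an assignment is the same as a pair of maps
    $\xi\colon U\to X$ and $\eta\colon V\to Y$.  Each $i$-port $z$, together with
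    its outgoing link, contributes $h_i(\sigma(z))$.  An edge $uv$ has $e$ copies
    of $B$ and $e/e_i$ ports for each $i$, so it contributes
    $C(\xi(u),\eta(v))$.  Therefore $\zeta(0)=Z_C(G)$.

    It remains to recover $\zeta(0)$.  Let $\Theta$ be the set of eigenvalues of
    the matrices $A_iR_i$.  This is a fixed finite set of non-zero algebraic
    numbers.  By the Jordan normal form, each entry of $Q_{i,k}$, as a function
    of $k\geq0$, is a linear combination of the sequences $k^j\theta^k$ with
    $\theta\in\Theta$ and $0\leq j<q$.

    Let $N$ be the number of links, and let $\Theta_N$ be the set of products of
    $N$ elements of $\Theta$, with repetition.  Then
    $|\Theta_N|\leq(N+1)^{|\Theta|}$.  By \eqref{eq:zeta}, $\zeta(k)$ is a linear
    combination of the sequences $k^j\mu^k$ with $\mu\in\Theta_N$ and
    $0\leq j<Nq$.  It therefore satisfies the linear recurrence whose
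    characteristic polynomial is
    \begin{equation*}
        \prod_{\mu\in\Theta_N}(z-\mu)^{Nq}=\sum_{k=0}^{T}\chi_kz^k.
    \end{equation*}
    The degree $T$ is polynomial in $N$, and the coefficients lie in a fixed
    number field and can be computed in polynomial time.  Since
    $0\notin\Theta_N$, we have $\chi_0\neq0$.  Hence
    \begin{equation*}
        Z_C(G)=\zeta(0)=-\frac1{\chi_0}\sum_{k=1}^T\chi_kZ(I_k)\,,
    \end{equation*}
    which is the required reduction.
\end{proof}


\end{document}
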